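\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\E{\mathbb E}
\def\N{\mathcal N}
\def\V{\mathcal V}
\def\Q{\mathcal Q}
\def\A{\mathcal A}
\def\Cc{\mathcal C}
\def\Oc{\mathcal O}
\def\Ec{\mathcal E}
\def\Hc{\mathcal H}
\def\Rc{\mathcal R}
\def\fa{\mathfrak a}
\def\fe{\mathfrak e}
\def\fh{\mathfrak h}
\def\fj{\mathfrak j}
\def\ft{\mathfrak t}
\def\fE{\mathfrak E}
\def\bN{\mathbf N}
\def\bD{\mathbf D}
\def\bV{\mathbf V}
\def\bX{\mathbf X}
\def\bW{\mathbf W}
\def\bT{\mathbf T}
\def\gd{\mathbf 1_{\rm g}}
\def\bd{\mathbf 1_{\rm b}}
\def\dk{\,d\bar k}
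\def\la{\langle}
\def\ra{\rangle}
\def\eps{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Lee--Huang--Yang dynamics]{The Lee--Huang--Yang correction to the dynamics of a dilute Bose gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{35Q55, 35Q31, 81V70, 82C10}

\begin{abstract}
We derive the first correction to Gross--Pitaevskii hydrodynamics from the many-body Schr\"odinger equation. More precisely, consider bosons in three dimensions at small density $\varrho$, in an arbitrarily large volume, with a fixed smooth repulsive potential of scattering length $\fa$. If the gas starts locally in its ground state, its mass and momentum densities follow the compressible Euler equations with the Lee--Huang--Yang pressure, as long as the solution is smooth and free of vacuum. The error is $o(\sqrt{\varrho\fa^3})$, which is smaller than the effect of the correction. The potential is not small, and neither condensation nor ergodicity is assumed.
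\end{abstract}

\maketitle

\section{Introduction}

Consider $N$ bosons on the torus $(\R/L\mathbb Z)^3$, evolving under the Hamiltonian
\[
H_N=-\sum_{j=1}^N\Delta_{x_j}+\sum_{i<j}v(x_i-x_j),
\]
where
\begin{equation}\label{Vhyp}
v\in C_0^\infty(\R^3)\ \text{is radial},\qquad v\ge0,\qquad v(0)>0 .
\end{equation}
Let $\fa$ be the scattering length of $v$, let $g=8\pi\fa$, and let $\varrho=N/L^3$.

For small $\varrho$ the first approximation to this evolution is the Gross--Pitaevskii equation. The theory of pair excitations \cite{LHY,Wu,GM} was designed to find the second. Its Hartree--Fock--Bogoliubov form couples the pairs to the condensate. Chong, Dong, Grillakis, Machedon and Zhao \cite{CDGMZ} proved global estimates for that system, uniform in $N$, for potentials $N^{3\beta-1}v(N^\beta x)$ with $\beta<1$, and Huang \cite{Huang} treated $\beta=1$. The question behind these equations is what the pairs do to the macroscopic motion. The expected answer \cite{PS} is that, on scales much larger than the healing length $(\varrho\fa)^{-1/2}$, they follow the flow adiabatically and add their zero-point energy to the equation of state. We prove this for the exact evolution.

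To write the limiting equations, define the Lee--Huang--Yang (LHY) energy
\begin{equation}\label{LHY}
\fe(\rho)=\frac12\int\Big(\sqrt{k^4+2g\rho k^2}-k^2-g\rho+\frac{g^2\rho^2}{2k^2}\Big)\dk=\frac{512\sqrt\pi}{15}(\fa\rho)^{5/2},
\end{equation}
where $d\bar k=(2\pi)^{-3}d^3k$. The pressure and the chemical potential are
\[
P(\rho)=\tfrac g2\rho^2+\tfrac32\varrho^{1/2}\fe(\rho),\qquad \mu(\rho)=g\rho+\varrho^{1/2}\fe'(\rho).
\]
The particles have mass $\frac12$, so the Euler equations on the unit torus $\T^3$ read
\begin{equation}\label{euler}
\partial_\tau\rho+2\dv(\rho u)=0,\qquad \partial_\tau(\rho u)+2\dv(\rho u\otimes u)+\nabla P(\rho)=0 .
\end{equation}
Fix a smooth solution $(\rho^0,u^0)$ on $[0,T]\times\T^3$ of \eqref{euler} with $\varrho=0$, such that $\rho^0>0$ and $\int\rho^0=1$. The system is symmetrizable hyperbolic. Hence for small $\varrho$ the solution $(\rho,u)$ with the same initial data exists on $[0,T]$ and depends smoothly on $\varrho^{1/2}$, see \cite{Majda}.

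Next we introduce the densities of the conserved quantities. Let $\Psi\in H^1$ be symmetric and normalized, and let $\la\cdot\ra_\tau$ be the expectation in $e^{-itH_N}\Psi$ at time $t=\tau L\varrho^{-1/2}$. The mass and momentum densities are the distributions on $\T^3$
\[
\rho_N[\varphi]=\frac1N\Big\la\sum_j\varphi(x_j/L)\Big\ra_\tau,\qquad
j_N[X]=\frac1{N\varrho^{1/2}}\re\Big\la\sum_jX(x_j/L)\cdot(-i\nabla_j)\Big\ra_\tau .
\]
We compare them with $(\rho,u)$ through a weak distance and a modulated energy:
\begin{align*}
d(\tau)&=\|\rho_N-\rho\|_{H^{-5}}+\|j_N-\rho u\|_{H^{-5}},\\
\Ec(\tau)&=\frac{\la H_N\ra}{N\varrho}-2j_N[u]+\rho_N\big[|u|^2-\mu(\rho)\big]+\int_{\T^3}P(\rho).
\end{align*}
Our main result is the following.

\begin{theorem}\label{main}
Assume \eqref{Vhyp}. There is a constant $C$, depending only on $v$ and $(\rho^0,u^0)$, such that along any sequence with $\varrho\to0$, $N\ge\varrho^{-11}$ and $\Ec(0)\le1$,
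\[
\sup_{0\le\tau\le T}\big(|\Ec(\tau)|+d(\tau)\big)\le C\big(|\Ec(0)|+d(0)\big)+o(\varrho^{1/2}).
\]
\end{theorem}

There is no upper bound on $N$. In particular, one may take the hydrodynamic limit $N\to\infty$ at fixed density first. Call the data \emph{well prepared} if $|\Ec(0)|+d(0)=o(\varrho^{1/2})$.

\begin{corollary}\label{cor}
Well prepared data exist whenever $N\ge N_0(\varrho)$, for a suitable function $N_0$. For all well prepared data with $N\ge\varrho^{-11}$,
\[
\frac{\rho_N-\rho^0}{\sqrt{\varrho\fa^3}}\to\rho^1,\qquad
\frac{j_N-\rho^0u^0}{\sqrt{\varrho\fa^3}}\to\rho^1u^0+\rho^0u^1\qquad\text{in }C([0,T];H^{-5}),
\]
where $(\rho^1,u^1)$ vanishes at $\tau=0$ and solves
\begin{align*}
&\partial_\tau\rho^1+2\dv(\rho^1u^0+\rho^0u^1)=0,\\
&\partial_\tau u^1+2u^0\cdot\nabla u^1+2u^1\cdot\nabla u^0+g\nabla\rho^1=-\frac{32g}{3\sqrt\pi}\nabla(\rho^0)^{3/2}.
\end{align*}
\end{corollary}

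Thus, unless $\rho^0$ is constant, the error of Gross--Pitaevskii hydrodynamics is exactly of order $\sqrt{\varrho\fa^3}$. At $\rho=1$, equation \eqref{euler} has the predicted relative shift $8\sqrt{\varrho\fa^3/\pi}$ of the speed of sound.

\begin{remark}
The scaling $\beta=1$ corresponds to $N=\varrho^{-1/2}$. The box is then one healing length wide, and no local correction is expected. In our regime the quantum pressure has relative size $(\varrho L^2)^{-1}\le\varrho^7$, which is why it is absent from \eqref{euler}. We do not treat hard cores, and the proof gives no rate for the $o(\varrho^{1/2})$.
\end{remark}

The static LHY formula was proved by Yau and Yin \cite{YY} (upper bound) and by Fournais and Solovej \cite{FS} (lower bound); see \cite{BBCOS} for general potentials. The time dependent Gross--Pitaevskii equation was derived in \cite{ESY,Pickl,BdOS}, and the fluctuations around it were described in \cite{COS}. For mean-field potentials, Bogoliubov theory holds uniformly in time \cite{NRS} and higher corrections are known \cite{BPPS}. Euler equations with the leading order pressure were derived in \cite{CSWZ,CSZ}, for potentials which are rescaled with $N$. At fixed density, Nachtergaele and Yau \cite{NY} derived the Euler equations for fermions under unproved assumptions on the dynamics. To our knowledge, no earlier work in the literature obtains the LHY term from the dynamics of the dilute gas.

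We end the introduction with the difficulties. As in the modulated energy and relative entropy methods \cite{Brenier,Yau,NY}, the conservation laws give, schematically,
\[
\partial_\tau\Ec=-2\Rc[\nabla u],\qquad (\text{linearized Euler})(\rho_N-\rho,\,j_N-\rho u)=(0,-\dv\Rc),
\]
where $\Rc$ is the microscopic stress minus its equilibrium value. Everything follows from
\begin{equation}\label{goal}
|\Rc|\le C\Ec+o(\varrho^{1/2}).
\end{equation}
At a fixed time one can only expect $|\Rc|\lesssim\Ec^{1/2}$. Indeed, the stress is linear in a perturbation of the pair correlations, while the energy is quadratic. We prove \eqref{goal} after averaging in time, by writing the linear terms as time derivatives, in the spirit of \cite{Var}.

This is done on two scales. In boxes much smaller than the healing length, almost all particles share one orbital. There we complete the square in the potential and kinetic energies, following ideas of \cite{FS} and \cite{Brooks,BBCO} respectively, and we correct the momentum by an explicit pair excitation operator. On larger scales we use the density fluctuation as the variable, as in \cite{BZ}, and a virial identity determines its covariance. All errors from the first step are proportional to the number of excitations in a small box, and these turn out to be smaller than the LHY energy.

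\section{Statement of the main local estimate}\label{sec:local}

In Sections \ref{sec:local}--\ref{sec:proof} and \ref{sec:count}, $n\to\infty$ is a real parameter running through a sequence, and
\[
H=-\sum_j\Delta_j+\sum_{i<j}V(x_i-x_j),\qquad V(x)=n^2v(nx).
\]
The particles live on a torus whose side tends to infinity, identified with a cube centered at $0$. Let $v$ be supported in $|x|\le R_0$. Two points are \emph{close} if their distance is at most $R_0/n$. We write $r=x-y$, $R=(x+y)/2$, and $\partial_S=r\cdot S(R)\nabla_r$ for a real symmetric matrix field $S$.

Operators are identified with their quadratic forms in $\Psi$. With the usual annihilation operators $a_x$, set
\begin{align*}
N[\varphi]&=\sum_j\varphi(x_j),\qquad J[X]=-i\sum_j\big(X(x_j)\cdot\nabla_j+\tfrac12\dv X(x_j)\big),\\
H[\varphi]&=\int\varphi(x)\|\nabla a_x\Psi\|^2+\frac12\iint\varphi(x)V(r)\|a_xa_y\Psi\|^2,\\
\Pi[S]&=2\int\la\nabla a_x\Psi,S(x)\nabla a_x\Psi\ra-\frac12\iint(\partial_SV)\|a_xa_y\Psi\|^2 .
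\end{align*}
If $S$ is the symmetric part of $\nabla X$, the local conservation laws are
\begin{equation}\label{cons}
i[H,N[\varphi]]=2J[\nabla\varphi],\qquad i[H,J[X]]=\Pi[S]-\tfrac12N[\Delta\dv X]+O(\|\nabla^3X\|_\infty\mathcal P).
\end{equation}
Here $\mathcal P$ counts the close pairs near the support of $X$. This term comes from the Taylor expansion of $X(x)-X(y)$ at $R$.

Let $\E=\E_n$ be a probability average over normalized symmetric functions $\Psi\in H^1$. A sequence of forms $\Oc=\Oc_n$ is \emph{local} if $|\Oc|\le C(H[1_U]+n)$, with $C$ and the bounded set $U$ independent of $n$. Its translate by $z$ is $\Oc^z$. The sequence $\E_n$ is \emph{stationary} if, for all local $\Oc$,
\begin{align}
&\E(\Oc^z-\Oc)\to0\quad\text{uniformly for bounded }z,\label{T}\\
&\E\,i[H,\Oc]\to0\quad\text{provided $t\mapsto\Oc(e^{-itH}\Psi)$ is $C^1$ for all $\Psi\in H^1$}.\label{S}
\end{align}

Fix a radial $\gamma\in C_0^\infty(\{|x|<\frac12\})$ with $\gamma\ge0$ and $\int\gamma=1$. We compare $\E$ with the ground state of density $n\delta$. For a constant symmetric matrix $S$, put
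\begin{gather*}
\bar\rho=n^{-1}\E N[\gamma],\qquad \ell_n=\tfrac12gn(2\delta\bar\rho-\delta^2),\\
e_n=\E H[\gamma]-\ell_n-\fe(\delta),\qquad \pi_n(S)=\E\Pi[\gamma S]-\big(\ell_n+\tfrac32\fe(\delta)\big)\tr S .
\end{gather*}

\begin{theorem}\label{local}
There are $\delta_0>0$ and $C$, depending only on $v$, such that for $0<\delta\le\delta_0$, every stationary sequence satisfies, for all large $n$ and all $S$,
\[
|\pi_n(S)|\le C|S|(e_n+C\delta^3),\qquad |\bar\rho-\delta|^2\le Cn^{-1}(e_n+1).
\]
\end{theorem}

The point is that $\delta^3\ll\fe(\delta)\sim\delta^{5/2}$. The smallness of $\delta$ is only a choice of units, in which the healing length is $\delta^{-1/2}$.

We record a consequence of \eqref{T}. Suppose that $\Oc[K]$ is local, linear in a compactly supported function $K(R)$ or $K(R,r)$, and covariant under translations. Then
\begin{equation}\label{avg}
\E\Oc[K]\ \text{depends only on}\ \textstyle\int K\,dR,\ \text{up to }o(1).
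\end{equation}
This follows from $K-\gamma\int K=\int\gamma(z)(K-K^z)dz+\int K(z)(\gamma^z-\gamma)dz$, written in the variable $R$.

Implicit constants never depend on $n$ or $\delta$. Terms $o(1)$ may depend on $\delta$, and $n$ is always large in terms of $\delta$.

\section{Estimates in a small box}\label{sec:box}

Let $B_s=(-s,s)^3$ and $B=B_6$. Fix $\chi\in C_0^\infty(B_4)$ with $0\le\chi\le1$ and $\chi=1$ on $B_3$, and let $\bar\chi=\int\chi$. Let $m=N[1_B]$, and let $\N$ be the number of particles in $L^2(B)$ which are orthogonal to $1_B$. Define
\[
\sigma(\varphi)=n^{-1/2}\Big(N[\varphi]-n\delta\int\varphi\Big),\qquad\sigma_B=\sigma(1_B).
\]
Our forms split according to the value of $m$. A sector is \emph{good} if $m\le M\delta n$ and \emph{bad} otherwise, and $\gd,\bd$ are the corresponding projections. The number $M\ge16|B|$ will be fixed in terms of $v$. Constants denoted $c_*,C_*$ do not depend on $M$; the others may. In bad sectors
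\begin{equation}\label{bad}
M\delta m\le m^2/n\le4\sigma_B^2 .
\end{equation}

We use the following standard bounds for functions supported in $B$. The operator $a(\varphi)$ does not increase $\N$ and is bounded by $m^{1/2}\|\varphi\|_2$. If $\int\varphi=0$, then $a(\varphi)$ and $a^*(\varphi)$ are bounded by $\|\varphi\|_2\N^{1/2}$ and $\|\varphi\|_2(\N+1)^{1/2}$, and
\begin{equation}\label{sig}
\gd\,\sigma(\varphi)^2\lesssim\delta\|\varphi\|_\infty^2(\N+1).
\end{equation}
If $K$ is symmetric, $\int K(x,y)dy=0$ and $\|K\|_2\le1$, then $\Cc_K=\iint Ka_xa_y$ satisfies
\begin{equation}\label{pair}
\begin{gathered}
\|\Cc_K\Psi\|\lesssim\|\N\Psi\|,\qquad\|\Cc_K^*\Psi\|\lesssim\|(\N+1)\Psi\|,\\
|\la\Cc_K\Psi,\Psi'\ra|\lesssim\|\N^{1/2}\Psi\|\,\|(\N+1)^{1/2}\Psi'\| .
\end{gathered}
\end{equation}
Finally, let $\alpha=a(\gamma)$ and $b_x=a_x-\alpha$. Since $a_xa_y-\alpha^2=a_xb_y+\alpha b_x$,
\begin{equation}\label{bb}
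\int_B\|b_x\Psi\|^2\lesssim\N,\qquad\iint_{B\times B}\|(a_xa_y-\alpha^2)\Psi\|^2\lesssim m\N .
\end{equation}

Let $f$ solve $2\Delta f=Vf$ with $f\to1$ at infinity. Then $f=1-\fa/(n|x|)$ for $|x|\ge R_0/n$. Testing the equation with $1$, $f$ and $x\cdot\nabla f$ gives
\begin{equation}\label{poh}
\int Vf=2\|\nabla f\|_2^2+\int Vf^2=\frac gn,\qquad\int(x\cdot\nabla V)f^2=4\|\nabla f\|_2^2-\frac{3g}n .
\end{equation}
Put $w=g\,\gamma*\gamma$, so that $0\le\hat w\le g$, and put $\omega=1-f-(8\pi n)^{-1}|x|^{-1}*w$. By Newton's theorem $\omega$ is supported in $|x|\le1$. Moreover,
\begin{equation}\label{omega}
-2\Delta\omega=Vf-\frac wn,\qquad|\nabla^j\omega|\lesssim\frac1{n(|x|+1/n)^{1+j}},\qquad|\nabla(f+\omega)|\lesssim\frac{|x|}n .
\end{equation}
In particular $\|\omega\|_2$, $\|\nabla\omega\|_1$ and $\|\nabla\omega\|_2^2$ are $O(1/n)$. We have $n\omega\to\Omega$ in $L^2$, where $\hat\Omega=(g-\hat w)/(2k^2)\ge0$. By Plancherel's theorem,
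\begin{equation}\label{cn}
c_n:=n^2\big(\|\nabla f\|_2^2-\|\nabla\omega\|_2^2\big)\to c_\infty=\int\Big(\frac{g^2}{4k^2}-k^2\hat\Omega^2\Big)\dk .
\end{equation}

Now we complete the squares. With $\omega_x=\omega(x-\cdot)$, define
\begin{gather*}
\Phi=\alpha^2\gd\Psi,\qquad Z_x=\nabla_x\big(a_x\Psi+a^*(\omega_x)\Phi\big),\qquad Y_{xy}=a_xa_y\Psi-f(r)\Phi,\\
D=\int\chi(x)\|Z_x\|^2,\qquad\V=\frac12\iint\chi(x)V(r)\|Y_{xy}\|^2 .
\end{gather*}
In bad sectors $D+\V=H[\chi]$. For a real symmetric kernel $K$ on $B\times B$, let
\[
\Q(K)=\frac1n\iint K(x,y)\big(2\re\la a_xa_y\Psi,\Phi\ra-\|\Phi\|^2\big).
\]

\begin{lemma}\label{energy}
Let $K_0=\frac14(\chi(x)+\chi(y))w(r)+\frac n2(\nabla\chi(x)-\nabla\chi(y))\cdot\nabla\omega(r)$. Then $\iint K_0=\frac g2\bar\chi$ and
\[
H[\chi]=D+\V+\Q(K_0)+c_n\bar\chi\,n^{-2}\|\Phi\|^2+O(\delta^2\N).
\]
\end{lemma}

\begin{proof}
Expand $D+\V$ and integrate the cross term of $D$ by parts. By \eqref{omega}, the two cross terms add up to $-\frac2n\re\iint K_0\la a_xa_y\Psi,\Phi\ra$. The terms quadratic in $\Phi$ are
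\[
\bar\chi\Big(\|\nabla\omega\|_2^2+\frac12\int Vf^2\Big)\|\Phi\|^2+\int\chi\|a(\nabla_x\omega_x)\Phi\|^2 .
\]
By \eqref{poh} the bracket is $g/(2n)-c_n/n^2$. Since $a(\nabla_x\omega_x)=\int\nabla\omega(x-y)b_y\,dy$, the last term is at most $C\|\nabla\omega\|_1^2\|\N^{1/2}\Phi\|^2\lesssim\delta^2\N$.
\end{proof}

\begin{lemma}\label{soft}
Let $\kappa(x)=\int K(x,y)dy$ and $\ell(\kappa)=2\delta N[\kappa]-n\delta^2\int\kappa$. If $|K|\lesssim1$, then
\begin{equation}\label{soft1}
\Q(K)=\gd\big(\ell(\kappa)+\sigma^{\otimes2}(K)-n^{-1}N[K(x,x)]\big)+O(\delta\N).
\end{equation}
If only $\sup_x\|K(x,\cdot)\|_2\lesssim1$, then
\begin{equation}\label{soft2}
\Q(K)=\gd\Big(\ell(\kappa)+\frac{\int\kappa}{|B|^2}\sigma_B^2\Big)+O\big(\delta(\N+1)+(\gd\sigma_B^2)^{1/2}(\delta(\N+1))^{1/2}\big).
\end{equation}
\end{lemma}

Here and below, square roots are taken of the values of the forms.

\begin{proof}
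In good sectors, $\sum_{i\ne j}K(x_i,x_j)-n\Q(K)=\iint K\|(a_xa_y-\alpha^2)\Psi\|^2$. Thus \eqref{soft1} follows from \eqref{bb}.

For \eqref{soft2}, let $K'=(\kappa(x)+\kappa(y))/|B|-\int\kappa/|B|^2$ on $B\times B$. The kernel $K-K'$ has zero marginals, so $|\Q(K-K')|\lesssim\delta(\N+1)$ by \eqref{pair}. Apply \eqref{soft1} to $K'$. We have $\sigma^{\otimes2}(K')=|B|^{-2}\sigma_B^2\int\kappa+2|B|^{-1}\sigma_B\sigma(\kappa')$, where $\kappa'$ is $\kappa$ minus its mean on $B$. Now use \eqref{sig}.
\end{proof}

\begin{lemma}\label{gap}
Let $\N'$ be defined like $\N$, with $B_3$ in place of $B$. Then $\N'\lesssim D+\delta^2(\N+1)$.
\end{lemma}

\begin{proof}
Apply Poincar\'e's inequality on $B_3$ to $x\mapsto a_x\Psi+a^*(\omega_x)\Phi$. The function $\omega_x-\omega_{x'}$ has mean zero and norm $O(1/n)$, so $\|a^*(\omega_x-\omega_{x'})\Phi\|^2\lesssim\delta^2(\N+1)$.
\end{proof}

Let $D^{\rm cl}$ be the part of $D$ coming from configurations in which some particle is close to $x$. The next lemma is proved in Section \ref{sec:count}.

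\begin{lemma}\label{count}
{\rm(a)} The Neumann ground state energy of $m'\ge\delta n$ particles in $B_3$ is at least $c_*m'^2/n$.

{\rm(b)} We have
\[
n^2\iint_{y\in B_2,\ |r|\le R_0/n}\|Y_{xy}\|^2\lesssim\V+D^{\rm cl}+\delta^3+o(1).
\]
The number of close pairs with one member in $B_2$ is $O(n^{-2}H[\chi])$.
\end{lemma}

By (a), the forms $m^2/n$ and $\sigma(\varphi)^2$ are local. So is
\[
\fE=D+\V+\N+\sigma_B^2+1 .
\]

\begin{lemma}\label{mult}
Let $F$ be a bounded Lipschitz function of finitely many $\sigma(\varphi_i)$ with $\varphi_i\in C_0^1$. Then $\fE(F\Psi)\le C_F\,\fE(\Psi)$.
\end{lemma}

\begin{proof}
Let $\Gamma_{ij}\Psi$ be the integral of $\gd\Psi$ against $\gamma(x_i)\gamma(x_j)$. In first quantization, $Z$ and $Y$ become $\nabla_j\Psi+\sum_{i\ne j}\nabla\omega(x_j-x_i)\Gamma_{ij}\Psi$ and $\Psi-f(x_i-x_j)\Gamma_{ij}\Psi$. We have $|\nabla_jF|\le C_Fn^{-1/2}$, and moving one particle anywhere changes $F$ by at most $C_Fn^{-1/2}$. Hence $|[\Gamma_{ij},F]\Psi|\le C_Fn^{-1/2}\Gamma_{ij}|\Psi|$ pointwise. Up to a factor $C_F$, commuting $F$ therefore costs
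\[
m/n+n^{-1}\big(\|\nabla\omega\|_2^2+\delta n\|\nabla\omega\|_1^2\big)(\delta n)^2
\]
in $D$, and $n^{-1}\|V\|_1(\delta n)^2$ in $\V$. The same argument for the projection onto $1_B$ gives a cost $m/n$ in $\N$. All of these are $O(1+\sigma_B^2)$.
\end{proof}

\section{Estimates for the stress}\label{sec:stress}

Let $S\in C_0^2(B_1)$. In this section constants may depend on $\|S\|_{C^2}$. The strain $S$ changes the pair correlation by $\eta=\partial_S\omega$. We remove its marginals by setting
\[
\eta_1(x)=n\int\eta(x,y)dy,\qquad\Theta=\eta_1\otimes\gamma+\gamma\otimes\eta_1-\Big(\int\eta_1\Big)\gamma\otimes\gamma,\qquad\tilde\eta=\eta-\frac\Theta n .
\]
These kernels are supported in $B_2\times B_2$. As $n\to\infty$, $\Theta\to\Theta_\infty$ in $C^2$, and in $C^\infty$ if $S$ is smooth.

Let $\theta$ be a smooth cutoff function of $N[\chi]/(\delta n)$, equal to $1$ on $[0,M]$ and to $0$ on $[2M,\infty)$. It commutes with number preserving operators which act in $B_3$. The corrector is
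\[
\A_S=-i\theta A_0,\qquad A_0=\Cc^*\alpha^2-\alpha^{*2}\Cc,\qquad\Cc=\frac12\iint\tilde\eta\,a_xa_y .
\]
Since $\|\tilde\eta\|_2\lesssim1/n$, \eqref{pair} gives
\begin{equation}\label{Abound}
\|\A_S\|\lesssim\delta^2n,\qquad\|\gd\A_S\Psi\|^2\lesssim n\delta^3\N+1 .
\end{equation}

\begin{proposition}\label{stress}
Let $K_S=-\frac12\partial_Sw+\frac12(\Delta_x+\Delta_y)\Theta+K_S^{\rm s}$, where
\[
K_S^{\rm s}=-\tfrac n4\partial_{\Delta S}\omega+n\big(\dv S(x)-\dv S(y)\big)\cdot\nabla\omega+n\big(S(x)+S(y)-2S(R)\big):\nabla^2\omega .
\]
Then
\begin{align*}
\Pi[S]+i[H,\A_S]={}&2\int\la Z_x,S(x)Z_x\ra+\Q(K_S)+c_Sn^{-2}\|\Phi\|^2\\
&+O\big(\V+D^{\rm cl}+\bd(D+\sigma_B^2)+\delta\N+\delta^3\big)+o(1),
\end{align*}
with $c_S=\frac23c_\infty\int\tr S-g\int\Theta_\infty(x,x)dx$. The marginal $\kappa_S$ of $K_S$ converges uniformly to $\frac g2\tr S$, and $\int\kappa_S=\frac g2\int\tr S$.
\end{proposition}

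Notice that $|K_S|\lesssim1/|r|$, so \eqref{soft2} applies to $K_S$.

\begin{proof}
Let $\fh=-\Delta_x-\Delta_y+V(r)$ and $\tilde\eta_x=\tilde\eta(x,\cdot)$. The commutation relations give
\begin{equation}\label{comm}
i[H,\A_S]=2\re\sum_{i=0}^4\la\Psi,T_i\theta\Psi\ra+2\re\sum_j\la\nabla_j\Psi,(\nabla_j\theta)A_0\Psi\ra,
\end{equation}
where $[H,\Cc^*\alpha^2]=\sum T_i$ with
\begin{gather*}
T_0=\frac12\iint(\fh\tilde\eta)a_x^*a_y^*\alpha^2,\qquad T_1=\iint V a_x^*a_y^*a^*(\tilde\eta_x)a_y\alpha^2,\qquad T_2=2\Cc^*a(\Delta\gamma)\alpha,\\
T_3=-2\Cc^*\iint V\gamma(x)a_y^*\alpha a_xa_y,\qquad T_4=-\Cc^*\iint V\gamma(x)\gamma(y)a_xa_y .
\end{gather*}

\emph{Bad sectors.} On the support of $\theta$ there are $O(\delta n)$ particles in $B_3$. The quantities $\|\nabla_x\tilde\eta\|_2^2$, $\iint V\tilde\eta^2$, $\sup_x\|\tilde\eta_x\|_2$, $\|V\|_1$ and the operator norm of $\nabla_x\tilde\eta$ are all $O(1/n)$. Integrate by parts once in $T_0$ and use Cauchy--Schwarz. Each $T_i$ then contributes $O(\delta n^{1/2}H[\chi]^{1/2}+\delta^2n)$. Since $|\nabla\chi|^2\lesssim\chi$, the last term of \eqref{comm} is $O(\delta m^{1/2}H[\chi]^{1/2})$. Also $|\Pi[S]|\lesssim H[\chi]$ by Lemma \ref{count}(b). By \eqref{bad}, all these terms are $O(D+\V+\sigma_B^2)$.

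\emph{Good sectors, error terms.} Here $\theta=1$. In $T_1,T_3,T_4$ substitute $a_xa_y\Psi=Y_{xy}+f\Phi$. We have
\[
\|\Cc\Psi\|^2\lesssim\delta\N/n,\qquad\iint V\|a^*(\tilde\eta_x)a_y\Phi\|^2\lesssim\delta^3(\N+1).
\]
Hence the terms containing $Y$ are $O(\V^{1/2}\delta^{3/2}(\N+1)^{1/2})$.

Since $\int\tilde\eta_x\,dx=0$, the rest of $T_1$ is $\iint Vf\la a(\tilde\eta_x)\Phi,b_y\Phi\ra=O(\delta^2\N)$. By \eqref{pair}, the rest of $T_3$ is
\[
-2\la\Cc\,a(\gamma*(Vf))\Psi,\alpha\Phi\ra=O\big(\delta^2\N^{1/2}(\N+1)^{1/2}\big).
\]
The rest of $T_4$ is $O(\delta\|\Cc\Psi\|)$. Finally, $|T_2|\lesssim\delta\N$ because $\int\Delta\gamma=0$. Altogether $T_1,\dots,T_4$ contribute $O(\V+\delta\N+\delta^3)+o(1)$.

\emph{Good sectors, main terms.} Complete the squares as in Lemma \ref{energy}:
\begin{align*}
\Pi[S]={}&2\int\la Z_x,SZ_x\ra-\frac12\iint(\partial_SV)\|Y_{xy}\|^2\\
&+\re\iint K^1\la a_xa_y\Psi,\Phi\ra-k^0\|\Phi\|^2+O(\delta^2\N).
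\end{align*}
Here
\[
K^1=2\dv_x\big(S(x)\nabla\omega(x-y)\big)+2\dv_y\big(S(y)\nabla\omega(y-x)\big)-(\partial_SV)f,
\]
and, by radial symmetry and \eqref{poh},
\[
k^0=\Big(\frac23\|\nabla\omega\|_2^2-\frac16\int(r\cdot\nabla V)f^2\Big)\int\tr S=\Big(\frac g{2n}-\frac{2c_n}{3n^2}\Big)\int\tr S .
\]
Lemma \ref{count}(b) controls the term with $Y$.

The kernel $K^1$ is singular, and $T_0$ cancels its singularity. Indeed $\fh=-2\Delta_r-\frac12\Delta_R+V$, so \eqref{omega} gives
\[
\fh\eta=\partial_S(Vf-w/n)-4S(R):\nabla^2\omega-\tfrac12\partial_{\Delta S}\omega+V\partial_S\omega .
\]
Therefore
\begin{equation}\label{cancel}
K^1+\fh\tilde\eta=\tfrac2nK_S+V\varpi,\qquad\varpi=\partial_S(f+\omega)-\Theta/n .
\end{equation}
On the support of $V$ we have $\varpi=-\Theta/n+O(n^{-3})$. Substituting $Y_{xy}+f\Phi$ once more,
\[
\re\iint V\varpi\la a_xa_y\Psi,\Phi\ra=-gn^{-2}\|\Phi\|^2\int\Theta_\infty(x,x)dx+O(\V)+o(1).
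\]
Since $\int K_S^{\rm s}\,dR=0$, we have $\iint K_S=-\frac12\iint\partial_Sw=\frac g2\int\tr S$. Adding up the multiples of $\|\Phi\|^2$ gives the formula.

Finally, integrate \eqref{cancel} in $y$. The result is $\kappa_S=-\frac n2\int\partial_S(Vf)\,dy=\frac g2\tr S+O(1/n)$.
\end{proof}

\section{Preliminary estimates for stationary sequences}\label{sec:prelim}

From now on $\E$ is stationary and $|S|\le1$.

\begin{lemma}\label{apriori}
If $M$ is large and then $\delta$ is small,
\begin{align}
\E\N&\lesssim\E D+\delta^2+o(1),\label{ND}\\
\E\bd\sigma_B^2&\le C_*\E\big(\gd1_{\{m>2|B|\delta n\}}\sigma_B^2+\bd(D+\V)\big)+o(1),\label{badsig}\\
\E\fE+|\pi_n(S)|+n|\bar\rho-\delta|^2&\lesssim e_n+1 .\label{crude}
\end{align}
\end{lemma}

\begin{proof}
The cube $B$ is the union of eight translates of $B_3$, each of which overlaps $B_3$. So $\N$ is bounded by a constant times the sum of nine translates of $\N'$. Lemma \ref{gap} and \eqref{T} now give \eqref{ND}.

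In a bad sector, one of the eight cubes contains at least $m/8>2|B|\delta n$ particles. Let $m'=N[1_{B_3}]$. By \eqref{T},
\[
\E\bd\sigma_B^2\le C_*\E\,1_{\{m'>2|B|\delta n\}}m'^2/n+o(1).
\]
On this event $m'^2/n\le4\sigma_B^2$, which we use in good sectors. In bad sectors we use Lemma \ref{count}(a). This proves \eqref{badsig}.

If $|\kappa|\le C_*$, then \eqref{avg} and \eqref{bad} give
\begin{equation}\label{lin}
\E\ell(\kappa)=\frac2g\ell_n\int\kappa+o(1),\qquad\bd|\ell(\kappa)|\le C_*M^{-1}\bd\sigma_B^2 .
\end{equation}
Thus Lemma \ref{energy} and \eqref{soft2} imply
\[
\bar\chi e_n\ge\E\big(D+\V+c_*\gd\sigma_B^2-C_*M^{-1}\bd\sigma_B^2\big)-C\delta\,\E(\N+1)-o(1).
\]
With \eqref{ND} and \eqref{badsig} this bounds $\E\fE$, and hence $n|\bar\rho-\delta|^2$. The bound on $\pi_n$ follows from Proposition \ref{stress}, \eqref{soft2} and \eqref{lin}, since $\E\,i[H,\A_{\gamma S}]\to0$.
\end{proof}

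To prove Theorem \ref{local} it is enough to prove the bound on $\pi_n$ for the limits along every free ultrafilter, and then to enlarge $C$. We fix an ultrafilter, and $\lim$ refers to it. By \eqref{crude} we may assume that $e=\lim e_n$ is finite. Write $\pi(S),\bD,\bV,\bN$ for the limits of $\pi_n(S),\E D,\E\V,\E\N$.

\subsection*{The limiting density field}
Regard $\sigma(\varphi)$ as a random variable under $\E|\Psi|^2$. By \eqref{bad}, \eqref{sig} and \eqref{crude}, $\E\sigma(\varphi)^2$ is bounded by a multiple of $\|\varphi\|_\infty^2$ for $\varphi$ supported in a given bounded set. In particular $\E\bd\to0$ and $N[\varphi]/n\to\delta\int\varphi$ in $L^2$. Comparing $\alpha$ with $\alpha_0=a(1_B)/|B|$, we also get $n^{-2}\E\|\Phi\|^2\to\delta^2$.

The variables $\sigma(\varphi)$ converge jointly in law to a translation invariant random field $s(\varphi)$, whose expectation we denote by $\mathbf E$. Its spectral measure $\nu$ is defined by
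\[
\mathbf E\,s(\varphi)^2=\int|\hat\varphi|^2d\nu,\qquad\varphi\in C_0^\infty .
\]
It is even, and its mass on unit balls is bounded. By continuity, $s(\varphi)$ makes sense for $\hat\varphi\in L^2(\nu)$.

Second moments need not converge, and we have to keep track of the loss. Let $\Hc$ be the Hilbert space obtained by completing the sequences of $N$-particle vectors $\psi=\psi_n(\Psi)$ with $\|\psi\|^2=\lim\E\|\psi_n\|^2<\infty$. A bounded continuous function $F$ of finitely many $\sigma(\varphi_i)$ acts on $\Hc$ by multiplication. The map $F(s)\mapsto F(\sigma)\Psi$ identifies $L^2(\mathbf E)$ with a subspace of $\Hc$, and $s(\varphi)$ is the orthogonal projection of $\gd\sigma(\varphi)\Psi$ onto that subspace. Put
\[
\Delta_{\rm g}=\|\gd\sigma_B\Psi-s(1_B)\|^2,\qquad\Delta_{\rm b}=\lim\E\bd\sigma_B^2 .
\]

Split $\gd\Psi=\Psi_0+\Psi_\perp$, according to whether $\N=0$ or $\N\ge1$. Let $\varphi$ be supported in $B$ with mean zero. In $\Psi_0$ the particles in $B$ are independent and uniform given $m$, so $\sigma(\varphi)$ has a bounded fourth moment. On $\Psi_\perp$ we use \eqref{sig} and $\N+1\le2\N$. This gives
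\begin{equation}\label{loss}
\|\gd\sigma(\varphi)\Psi-s(\varphi)\|^2=\lim_{t\to\infty}\lim\E\,\gd1_{\{|\sigma(\varphi)|>t\}}\sigma(\varphi)^2\lesssim\delta\bN\|\varphi\|_\infty^2 .
\end{equation}

\begin{lemma}\label{softlim}
Let $K=K_0$ or $K=K_{\gamma S}$, and let $\hat K(k)=\lim\iint Ke^{-ik\cdot r}$. Then
\[
\lim\Big(\E\Q(K)-\frac2g\ell_n\iint K\Big)=\int\hat K\,(d\nu-\delta\dk)+\frac{\hat K(0)}{|B|^2}\Delta_{\rm g}+{\rm Err},
\]
where $|{\rm Err}|\le C_*M^{-1}\Delta_{\rm b}+C\delta\bN+C(\delta\bN)^{1/2}(\Delta_{\rm g}+\Delta_{\rm b})^{1/2}$.
\end{lemma}

\begin{proof}
The kernel $K$ is the sum of a smooth kernel and a kernel $K^{\rm s}$, which is the second term of $K_0$ or is $K^{\rm s}_{\gamma S}$. It is supported in $R\in B_5$, $|r|\le1$. It satisfies $\int K^{\rm s}dR=0$, and all its $R$ derivatives are $O(1/|r|)$. Let
\[
K^\natural=K^{\rm s}-\gamma(r)\int K^{\rm s}(R,r')\,dr' .
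\]
The integrals of $K^\natural$ in $R$ and in $r$ both vanish. With $\alpha_R=a(\gamma(\cdot-R))$, we therefore have
\[
\Q(K^\natural)=\frac2n\re\iint K^\natural\la(a_xa_y-\alpha_R^2)\Psi,\Phi\ra .
\]
Replace $\Phi$ by $\Phi_R=\alpha_R^21_{\{N[1_{R+B_1}]\le M\delta n\}}\Psi$. The new form is covariant, so its average tends to $0$ by \eqref{avg}. In each sector the left vector has $L^2(dxdy)$ norm $O((m\N)^{1/2})$. The difference $\Phi-\Phi_R$ is $O((\delta n\N)^{1/2})$ in good sectors and $O(\delta n)$ in bad ones. By \eqref{bad}, the replacement costs $O(\delta\bN+(\delta\bN\Delta_{\rm b})^{1/2})$.

The kernel $K-K^\natural$ converges in $C_0^\infty(B\times B)$ and has the same $R$ integral as $K$. We apply \eqref{soft1} and \eqref{lin} to it. To pass to the limit in $\gd\sigma^{\otimes2}$, expand the kernel in its absolutely convergent Fourier series on $B\times B$. The loss in the constant mode is $\Delta_{\rm g}$, and \eqref{loss} bounds the loss in every other mode.
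\end{proof}

For a $C^1$ vector field with $|X|\lesssim\chi$, define
\[
\zeta(X)=\frac{\gd}{\sqrt n}\int X(x)\cdot a_x^*Z_x\,dx,\qquad\vartheta(X)=\frac{\gd}{\sqrt n}\sum_jX(x_j)\cdot\nabla_j\Psi,
\]
and $\fj(X)=\vartheta(X)+\frac12s(\dv X)$. By Cauchy--Schwarz, $\|\zeta(X)\|^2\lesssim\delta\bD$.

\begin{lemma}\label{current}
The vector $\vartheta(X)$ belongs to $\Hc$, and for real $\varphi$ with $\hat\varphi\in L^2(\nu+d\bar k)$,
\begin{align}
\|\zeta(X)-\vartheta(X)+\delta s(\Omega*\dv X)\|&\lesssim(\delta^3\bN)^{1/2}\|X\|_{C^1},\label{zeta}\\
\re\la s(\varphi),\fj(X)\ra&=\frac\delta2\int\varphi\dv X .\label{ccr}
\end{align}
\end{lemma}

\begin{proof}
We have $\zeta(X)-\vartheta(X)=n^{-1/2}\iint Ga_x^*a_y^*\Phi$, where $G=\frac12(X(x)-X(y))\cdot\nabla\omega(r)$. The marginal of $G$ is $-\varphi_n/(2n)$, where $\varphi_n=n\omega*\dv X$ has mean zero and tends to $\Omega*\dv X$ uniformly. Thus
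\[
\zeta(X)-\vartheta(X)=-n^{-3/2}a^*(\varphi_n)\alpha_0^*\Phi+n^{-1/2}\Cc_{G'}^*\Phi,
\]
where $G'$ has zero marginals and $\|G'\|_2\lesssim\|X\|_{C^1}/n$.

On $\Psi_\perp$, both terms and also $\delta\sigma(\varphi_n)\Psi_\perp$ have squared norm $O(\delta^3\N\|X\|_{C^1}^2)$. On $\Psi_0$ the second term tends to zero, and the first equals $-\frac{m-1}{n|B|}\sigma(\varphi_n)\Psi_0$. In $\Hc$ this is $-\delta\sigma(\varphi_n)\Psi_0$, since $\E\sigma_B^2$ is bounded. Together with \eqref{loss}, this proves \eqref{zeta}.

Let $\varphi\in C_0^\infty$ and let $F=F(\sigma(\varphi))$, with $F$ and $F'$ bounded. Integration by parts gives
\[
2\re\Big\la F\Psi,n^{-1/2}\sum_jX(x_j)\cdot\nabla_j\Psi\Big\ra=-F\sigma(\dv X)-n^{-1}F'N[X\cdot\nabla\varphi].
\]
Bad sectors contribute $O(D^{1/2}(\bd m/n)^{1/2})$ to the left side, and the average of this tends to zero by \eqref{bad}. Take the limit and let $F$ tend to the identity. This gives \eqref{ccr} for $\varphi\in C_0^\infty$, and the general case follows by density.
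\end{proof}

\section{Proof of Theorem \ref{local}}\label{sec:proof}

Define the radial symbols
\[
A=1+2\delta\hat\Omega,\qquad\lambda=\Big(A^2+\frac{2\delta\hat w}{k^2}\Big)^{1/2},\qquad\hat q=\frac{\lambda-A}{2\delta},\qquad\lambda_0=\Big(1+\frac{2g\delta}{k^2}\Big)^{1/2}.
\]
Then $A\ge1$, $\hat q\ge0$, and
\begin{equation}\label{symb}
A\hat q+\delta\hat q^2=\frac{\hat w}{2k^2},\qquad\lambda^2=\lambda_0^2+4\delta^2\hat\Omega^2 .
\end{equation}
We write $\lambda\varphi$ for the action of the Fourier multiplier $\lambda$. The multipliers $\lambda$ and $\hat q$ will only be applied to derivatives. The resulting symbols are locally bounded, and we give them the value $0$ at $k=0$.

Bogoliubov theory predicts that $\nu$ equals $d\nu_0=\delta\lambda_0^{-1}\dk$. Put
\[
\bT=\int\la k\ra^{-20}d|\nu-\nu_0|,\qquad\bW=\delta\int\la k\ra^6k^2\hat q^2\,d\nu .
\]
Both are finite. By \eqref{symb}, $\hat q\le\hat w/(2k^2)$ and $\delta k^2\hat q^2\le\hat w/2$. Hence
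\begin{equation}\label{W}
\bW\lesssim\delta^2+\bT .
\end{equation}

\subsection*{Completing the square at large distances}
Let $\mathcal Z$ be the analogue of $\Hc$ for families such as $(Z_x)$, with squared norm $\lim\E\int\chi\|Z_x\|^2$. For a matrix field with $|S(x)|\lesssim\chi(x)$, write $\la Z,SZ\ra=\lim\E\int\la Z_x,S(x)Z_x\ra$.

Let $\xi(x)=\sum_pX_p(x)F_p$ be a finite sum, where the $X_p$ are smooth vector fields and the $F_p$ are bounded continuous functions of finitely many $\sigma(\varphi_i)$. Put $\Xi_x=n^{-1/2}a_x\xi(x)\Psi$. Since $N[\varphi]/n\to\delta\int\varphi$,
\begin{equation}\label{Xi}
\la\Xi,S\Xi\ra=\delta\,\mathbf E\int\xi\cdot S\xi,\qquad\frac{\gd}{\sqrt n}\int X\cdot a_x^*\Xi_x=\delta\int X\cdot\xi\quad\text{in }\Hc .
\end{equation}
The restrictions of $\Xi$ to bad sectors, and to configurations with a particle close to $x$, vanish in $\mathcal Z$. This follows from \eqref{bad}, and from Lemma \ref{count}(b) together with $\E H[\chi]=O(n)$.

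By continuity all this extends to square integrable random fields $\xi$. We take $\xi=\nabla q*s$, and set
\[
Z'=Z+\Xi,\qquad\bD'=\|Z'\|_{\mathcal Z}^2,\qquad\bX=\bD'+\bV+\Delta_{\rm g}+\nu(\{0\}).
\]
Then $\bD\lesssim\bD'+\bW$. From \eqref{ND}, \eqref{badsig} and the vanishing just mentioned,
\begin{equation}\label{defects}
\bN\lesssim\bD'+\bW+\delta^2,\qquad\lim\E(D^{\rm cl}+\bd D)\le2\bD',\qquad\Delta_{\rm b}\le C_*\bX .
\end{equation}

Define $\ft(X)=\fj(X)-\frac12s(\lambda\dv X)$. By \eqref{zeta} and \eqref{Xi}, this vector differs from $n^{-1/2}\gd\int X\cdot a_x^*Z'_x$ by $O((\delta^3\bN)^{1/2})$. So for a fixed $X$,
\begin{equation}\label{tbound}
\|\ft(X)\|^2\lesssim\delta\bD'+\delta^3\bN .
\end{equation}

\begin{lemma}\label{kinetic}
Let $S(x)$ be $\chi(x)\,{\rm Id}$, or $\gamma(x)$ times a constant matrix, and let $\bar S=\int S(x)dx$. Then
\[
\la Z,SZ\ra=\la Z',SZ'\ra-I_\nu(\bar S)+O\big(\delta(\bN\bW)^{1/2}\big),
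\]
where $I_\nu(\bar S)=\int_{k\ne0}k\cdot\bar Sk\,\big(\frac{\hat w}{2k^2}d\nu-\delta\hat q\dk\big)$.
\end{lemma}

\begin{proof}
Multiply $\xi$ by a cutoff which equals $1$ on $B_4$ and is supported in $B$, and expand it in a real Fourier series. On $B_4$ we get $\xi=\sum_pX_ps(\varphi_p)$, with
\[
\sum_p\|X_p\|_{C^1}\|s(\varphi_p)\|\lesssim\big(\mathbf E\|\xi\|_{H^3(B)}^2\big)^{1/2}\lesssim(\bW/\delta)^{1/2}.
\]
We have $\la Z,S\Xi\ra=\sum_p\la\zeta(SX_p),s(\varphi_p)\ra$. By \eqref{zeta} we may replace $\zeta(X)$ by $\fj(X)-\frac12s(A\dv X)$, at a total cost $O(\delta(\bN\bW)^{1/2})$. Then \eqref{ccr} gives
\[
2\re\la Z,S\Xi\ra=\int k\cdot\bar Sk\,\hat q\,(A\,d\nu-\delta\dk)+O\big(\delta(\bN\bW)^{1/2}\big).
\]
Also $\la\Xi,S\Xi\ra=\delta\int k\cdot\bar Sk\,\hat q^2d\nu$. By \eqref{symb} the two integrals add up to $I_\nu(\bar S)$.
\end{proof}

\subsection*{The virial identity}
The next estimate is linear in $\bX$. It depends on stationarity in time.

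\begin{proposition}\label{virial}
We have $\bT\lesssim\bX+\delta\bN+\delta^3$.
\end{proposition}

\begin{proof}
Let $\gamma_1$ be the product of $\gamma*\gamma$ and the inverse Fourier transform of $\la k\ra^{-10}$. Then $\gamma_1\in C_0^6(B_1)$ and $\hat\gamma_1\sim\la k\ra^{-10}$. Put $\Lambda=\frac12k^2(\lambda^2+\lambda_0^2)$, so that $\Lambda\sim k^2+\delta$. Take any real even $\beta\in C_0^\infty$ with $k^2\Lambda|\hat\beta|\le2$. For $l\in\{1,2,3\}$ let
\[
X=\gamma_1\mathbf e_l,\qquad\psi=\dv X,\qquad\varphi=\partial_l\beta*\gamma_1,
\]
and let $S$ be the symmetric part of $\nabla X$.

\emph{Step 1: the current along $\nabla\varphi$.} The field $\nabla\varphi$ is a superposition of translates of the fields $\gamma_1\mathbf e_i$. Accordingly we define
\[
\vartheta(\nabla\varphi)=\sum_i\int\partial_i\partial_l\beta(z)\,\vartheta^z(\gamma_1\mathbf e_i)\,dz,
\]
where $\vartheta^z$ is the whole construction translated to the box $B+z$. Define $\fj(\nabla\varphi)$ and $\ft(\nabla\varphi)$ from it as before. The proof of \eqref{ccr} applies to $\fj(\nabla\varphi)$.

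Suppose that $\|\psi^0\|^2$ is a local form, and that the vectors $\psi^z$ are its translated versions. Then $\|\int\beta'(z)\psi^zdz\|\le\|\hat\beta'\|_\infty\|\psi^0\|$ in $\Hc$, for every $\beta'\in C_0^\infty$. To see this, average over translations in a large cube using \eqref{T}, apply Plancherel's theorem in $z$, and let the cube grow. We apply this to $\ft(\gamma_1\mathbf e_i)$, after approximating its $s$ term by a bounded Lipschitz function of some $\sigma(\varphi')$ with $\varphi'\in C_0^\infty$. Since $k^2|\hat\beta|\lesssim1/\delta$, \eqref{tbound} yields
\begin{equation}\label{tphi}
\|\ft(\nabla\varphi)\|\lesssim\delta^{-1}(\delta\bD'+\delta^3\bN)^{1/2}.
\end{equation}

\emph{Step 2: a cutoff.} Let $\varphi_1=\psi$ and $\varphi_2=\Delta\varphi$. Let $\varphi_3,\dots,\varphi_I$ be translates of a fixed function in $C_0^\infty(B_8)$, with values in $[0,1]$ and equal to $1$ on $B_7$. The translations run over the integer points of a ball much larger than the supports of $\beta$ and $\varphi$. For $t\ge1$ put
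\[
F=t\tanh(\sigma(\varphi)/t)\prod_{i=1}^I\theta_1(\sigma(\varphi_i)/t^2),
\]
where $\theta_1\in C_0^\infty(\R)$ has values in $[0,1]$ and equals $1$ near $0$. The derivative $F_0$ with respect to the variable $\sigma(\varphi)$ lies in $[0,1]$ and tends to $1$ pointwise as $t\to\infty$. All other derivatives of order one or two are $O(1/t)$.

For large $n$, on the support of $F$ and its derivatives, $N[\varphi_i]\le M\delta n$ for $i\ge3$. In particular $B$ and all the boxes of Step 1 are good there.

On the same set, $n^{-1/2}J[\nabla\varphi_i]\Psi$ is bounded in $\Hc$, uniformly in $t$. Indeed, split $\nabla\varphi_i$ into pieces supported in translates of $B_3$. In good sectors use Lemma \ref{current}. In bad sectors use Cauchy--Schwarz and $|\nabla\varphi_i|^2\le C\sum_{j\ge3}\varphi_j$. The chain rule therefore gives
\[
i[H,F]\Psi=-2iF_0\,\fj(\nabla\varphi)+O(1/t)\quad\text{in }\Hc,
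\]
with a constant which may depend on everything except $t$.

\emph{Step 3: the identity.} Let $\Oc=n^{-1/2}(J[X]+\A_S)$. We have $\int\kappa_S=0$. So \eqref{cons}, Proposition \ref{stress} and \eqref{soft2} give
\[
i[H,\Oc]=2\delta\sigma(\kappa_S)-\tfrac12\sigma(\Delta\psi)+O(n^{-1/2}\fE).
\]
By polarization and Lemma \ref{mult}, the remainder is still $O(n^{-1/2}\fE)$ when evaluated between $F\Psi$ and $\Psi$.

On the support of $F$ we have $\Oc\Psi=-i\fj(X)+\mathbf a$ in $\Hc$, where $\|\mathbf a\|^2\lesssim\delta^3\bN$ by \eqref{Abound}. Apply \eqref{S} to the form $\re\la F\Psi,\Oc\Psi\ra$. The result is
\[
2\re\la F_0\,\fj(\nabla\varphi),\fj(X)+i\mathbf a\ra+\mathbf E\big[F\,s(g\delta\psi-\tfrac12\Delta\psi)\big]=O(1/t).
\]
Insert $\fj(\nabla\varphi)=\ft(\nabla\varphi)+s_1$ and $\fj(X)=\ft(X)+s_2$, where $s_1=\frac12s(\lambda\Delta\varphi)$ and $s_2=\frac12s(\lambda\psi)$. As $t\to\infty$, $F_0s_i\to s_i$ and $F\to s(\varphi)$ in $L^2(\mathbf E)$. By \eqref{ccr},
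\[
2\re\big(\la s_1,\fj(X)\ra+\la\fj(\nabla\varphi),s_2\ra-\la s_1,s_2\ra\big)=\int\hat\varphi\,\overline{\hat\psi}\,\big(\tfrac12k^2\lambda^2d\nu-\delta k^2\lambda\dk\big).
\]
Since $g\delta+\frac12k^2=\frac12k^2\lambda_0^2$, we obtain
\begin{equation}\label{vir}
\Big|\int k_l^2\hat\beta\hat\gamma_1^2\,(\Lambda\,d\nu-\delta k^2\lambda\dk)\Big|\lesssim\|\ft(\nabla\varphi)\|\big(\|\ft(X)\|+\|\mathbf a\|\big)+\|s_1\|\|\mathbf a\| .
\end{equation}

\emph{Step 4: duality.} We have $\|s_1\|^2\lesssim\int\Lambda^{-1}\hat\gamma_1^2d\nu\lesssim\delta+\bT/\delta$. With \eqref{tbound} and \eqref{tphi}, the right side of \eqref{vir} is $O(\bD'+\delta\bN+\delta\bT+\delta^3)$, uniformly in $\beta$. On the left, $\delta k^2\lambda/\Lambda=\delta/\lambda_0+O(\delta^3)$ by \eqref{symb}.

Every real even function in $C_0^\infty(\R^3\setminus\{0\})$ which is bounded by $1$ is a uniform limit of functions $k^2\Lambda\hat\beta$ with $\beta$ as above. This is because $C_0^\infty$ is dense in the Schwartz class. Sum \eqref{vir} over $l$ and take the supremum over $\beta$:
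\[
\bT\lesssim\nu(\{0\})+\bD'+\delta\bN+\delta\bT+\delta^3 .
\]
For small $\delta$ the term $\delta\bT$ is absorbed.
\end{proof}

Combining Proposition \ref{virial} with \eqref{W} and \eqref{defects}, we get for small $\delta$
\begin{equation}\label{close}
\bN+\bW\lesssim\bX+\delta^2,\qquad\bT\lesssim\bX+\delta^3 .
\end{equation}

\subsection*{The energy}
Use Lemmas \ref{energy}, \ref{softlim} and \ref{kinetic}, with $\hat K_0=\frac12\bar\chi\hat w$. The integrals against $\nu$ cancel, except for the atom at $0$:
\[
\bar\chi(e+\fe(\delta))=\bar\chi e_*+\bD'+\bV+\frac{g\bar\chi}2\Big(\frac{\Delta_{\rm g}}{|B|^2}+\nu(\{0\})\Big)+{\rm Err}+O(\delta(\bN+\bW)).
\]
Here $e_*=c_\infty\delta^2-\delta\int(\frac12\hat w-k^2\hat q)\dk$. By \eqref{LHY}, \eqref{cn} and \eqref{symb},
\[
e_*-\fe(\delta)=\delta^2\int k^2\hat\Omega^2\Big(\frac2{\lambda+\lambda_0}-1\Big)\dk=O(\delta^3),
\]
because $1\le\lambda_0\le\lambda\le1+C\delta/k^2$ and $\hat\Omega\in L^2$.

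Fix $M$ so large that the term $C_*M^{-1}\Delta_{\rm b}$ in Err is absorbed, using \eqref{defects}. For small $\delta$ the other errors are absorbed by Young's inequality and \eqref{close}, up to $O(\delta^3)$. We conclude that
\begin{equation}\label{coercive}
\bX\lesssim e+C\delta^3 .
\end{equation}

\subsection*{The stress}
Apply Proposition \ref{stress} to $\gamma S$, and recall that $\E\,i[H,\A_{\gamma S}]\to0$. Let $\hat\Theta(k)=\iint\Theta_\infty e^{-ik\cdot r}$. Then
\[
\hat K_{\gamma S}=\tfrac12(\tr S+k\cdot S\nabla)\hat w-k^2\hat\Theta .
\]
Lemmas \ref{softlim} and \ref{kinetic}, with \eqref{defects} and \eqref{close}, give
\begin{align*}
\pi(S)+\tfrac32\fe(\delta)\tr S={}&-2I_\nu(S)+\tfrac23c_\infty\delta^2\tr S+\int\hat K_{\gamma S}(d\nu-\delta\dk)\\
&-g\delta^2\int\hat\Theta\dk+O(\bX+\delta^3).
\end{align*}
By \eqref{close} we may replace $\nu$ by $\nu_0$. Since $\nu_0$ is radial,
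\[
-2I_{\nu_0}(S)+\tfrac23c_\infty\delta^2\tr S=\tfrac23\tr S\Big(e_*-\frac12\int\hat w\,(d\nu_0-\delta\dk)\Big).
\]
So, with $b=\frac16\hat w\tr S+\frac12k\cdot S\nabla\hat w-k^2\hat\Theta$,
\begin{equation}\label{almost}
\pi(S)+\tfrac32\fe(\delta)\tr S=\tfrac23\fe(\delta)\tr S+\int b\,(d\nu_0-\delta\dk)-g\delta^2\int\hat\Theta\dk+O(\bX+\delta^3).
\end{equation}

The function $\delta/\lambda_0-\delta+g\delta^2/k^2$ is $O(\delta^3/k^4)$. Differentiating \eqref{LHY} in $g$ shows that its integral is $5\fe(\delta)/g$. Also $b$ is an even Schwartz function, so $|b(k)-b(0)|\lesssim\min(k^2,1)$. Hence
\[
\int b\,(d\nu_0-\delta\dk)=\frac{5b(0)}g\fe(\delta)-g\delta^2\int\frac b{k^2}\dk+O(\delta^3).
\]
Now $b(0)=\frac g6\tr S$. Since $\dv(k/k^2)=1/k^2$, we have $\int bk^{-2}\dk=-\int\hat\Theta\dk$. Thus the terms with $\hat\Theta$ cancel in \eqref{almost}. As $\frac23+\frac56=\frac32$, we are left with $\pi(S)=O(\bX+\delta^3)$. Together with \eqref{coercive} and \eqref{crude}, this proves Theorem \ref{local}. \qed

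\section{Estimates for the nonlinear equation}\label{sec:euler}

Let $n=\varrho^{-1/2}$, and measure lengths in units of $n$. Then $H_N/\varrho$ becomes the operator $H$ of Section \ref{sec:local}, on a torus of side $1/\eps=L/n$. We have $N=n\eps^{-3}$ and $\tau=\eps t$, and the hypothesis on $N$ says that $\eps\le n^{-7}$.

Put $\Pi_N[S]=N^{-1}\Pi[S(\eps\,\cdot)]$, where a general matrix acts through its symmetric part. The assumption $\Ec(0)\le1$, Cauchy--Schwarz and conservation of energy give $\la H\ra\le CN$. By Lemma \ref{count}(b), the measures $\rho_N$, $j_N$ and $\Pi_N$ then have bounded total variation. By \eqref{cons},
\begin{equation}\label{macro}
\partial_\tau\rho_N[\varphi]=2j_N[\nabla\varphi],\qquad\partial_\tau j_N[X]=\Pi_N[\nabla X]+O(\eps^2\|X\|_{C^3}).
\end{equation}
Define
\[
\Rc=\Pi_N-2u\otimes j_N-2j_N\otimes u+2\rho_Nu\otimes u-\big(P(\rho)+P'(\rho)(\rho_N-\rho)\big){\rm Id}.
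\]

\begin{proposition}\label{flux}
Uniformly in $\tau\le T$ and $S\in C^1([0,T]\times\T^3)$,
\[
\Big|\int_0^\tau\Rc[S]\Big|\le C\|S\|_\infty\int_0^\tau|\Ec|+o(1/n)\|S\|_{C^1}.
\]
\end{proposition}

\begin{proof}
Let $h=1/\lceil n^{1.1}\rceil$, so that $nh\to0$ and $n\eps h^{-5}\to0$. Take a partition of unity $\sum_ch^4\mathsf w_c=1$ on $\R\times\T^3$. Here the $\mathsf w_c$ are smooth probability densities, supported in cells of diameter $O(h)$, with $|\nabla\mathsf w_c|\le Ch^{-5}$. We keep only the cells contained in $(0,\tau)\times\T^3$. In each of them we replace $\rho,u,S$ by constants $\rho_c,u_c,S_c$, with $u_c\in2\pi\eps\mathbb Z^3$.

Let $\Rc_c$, $\Ec_c$ and $\bar\rho_c$ be the resulting $\mathsf w_c$-averages of $\Rc$, of the density of $\Ec$, and of $\rho_N$. Then
\begin{equation}\label{cells}
\int_0^\tau\Rc[S]=\sum_ch^4\,\Rc_c:S_c+O(h\|S\|_{C^1}),\qquad\int_0^\tau\Ec=\sum_ch^4\Ec_c+O(h).
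\end{equation}

Choose one cell for each $n$. Let $\E$ be the $\mathsf w_c$-average of the wave functions
\[
\Psi^{\tau',y}(x_1,\dots,x_N)=e^{-iu_c\cdot\sum x_j}\big(e^{-i\tau'H/\eps}\Psi\big)(x_1+y/\eps,\dots,x_N+y/\eps).
\]
Up to a phase, a translation by $z$ shifts $y$ by $\eps z$. By Galilean invariance, $e^{-itH}$ shifts $(\tau',y)$ by $\eps t(1,2u_c)$. A local form satisfies $\int_{\T^3}|\Oc(\Psi^{\tau',y})|dy\le Cn$. Moving the shifts onto $\mathsf w_c$, we see that the quantities in \eqref{T} and \eqref{S} are $O(n\eps h^{-5})$. So $\E$ is stationary.

Fix $\delta\le\delta_0$, and change the unit of length by the factor $\varsigma=(\delta/\rho_c)^{1/2}$. This replaces $n$ by $n'=\varsigma n$ and the density $n\rho_c$ by $n'\delta$. It multiplies energy densities and stresses by $\varsigma^5$. Up to $o(1)$, the quantities in Theorem \ref{local} become $\bar\rho=\varsigma^2\bar\rho_c$ and
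\begin{align*}
e_{n'}&=\varsigma^5\big(n\Ec_c+\fe'(\rho_c)(\bar\rho_c-\rho_c)\big),\\
\pi_{n'}(S)&=\varsigma^5\big(n\Rc_c:S+\tfrac32\fe'(\rho_c)(\bar\rho_c-\rho_c)\tr S\big).
\end{align*}
The second estimate of the theorem shows that $\bar\rho_c-\rho_c=o(1)(e_{n'}+2)$. The first one then gives, for large $n$,
\[
n|\Rc_c|\le C(n\Ec_c+C\delta^{1/2}),
\]
with $C$ independent of $\delta$. The cells were chosen arbitrarily, so for large $n$ this holds in all cells at once. Insert it in \eqref{cells}, let $n\to\infty$, and then let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We differentiate $\Ec$ using \eqref{macro}, and write $j_N=\rho_Nu+\tilde j$. The coefficient of $\tilde j$ is $-2(\partial_\tau u+2u\cdot\nabla u+\nabla\mu)$, which vanishes by \eqref{euler} since $P'=\rho\mu'$. The other terms which do not contain $\Rc$ are
\[
-\rho_N\big[(\partial_\tau+2u\cdot\nabla)\mu+2P'\dv u\big]+\int\big(\partial_\tau P-2(P-\rho P')\dv u\big).
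\]
Both vanish by the continuity equation. Thus $\partial_\tau\Ec=-2\Rc[\nabla u]+O(\eps^2)$. Proposition \ref{flux} and Gronwall's inequality give
\[
\sup_\tau|\Ec(\tau)|\le C|\Ec(0)|+o(1/n).
\]

Next consider the adjoint of the linearized Euler system,
\[
\partial_\tau\varphi+P'(\rho)\dv X-2u\otimes u:\nabla X=0,\qquad\partial_\tau X+2\nabla\varphi+2(\nabla X+\nabla X^T)u=0 .
\]
It is symmetrizable hyperbolic because $P'(\rho)>0$. Solve it backwards from time $\tau$, with data in the unit ball of $H^5$. Then $X$ is bounded in $C^3(\T^3)$, and $\nabla X$ is bounded in $C^1([0,\tau]\times\T^3)$. By \eqref{macro} and \eqref{euler},
\[
\partial_\tau\big((\rho_N-\rho)[\varphi]+(j_N-\rho u)[X]\big)=\Rc[\nabla X]+O(\eps^2).
\]
Integrate in time and apply Proposition \ref{flux} again. We get $d(\tau)\le C(d(0)+|\Ec(0)|)+o(1/n)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The limits follow from Theorem \ref{main} and the expansion $(\rho,u)=(\rho^0,u^0)+\sqrt{\varrho\fa^3}(\rho^1,u^1)+O(\varrho)$.

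For the existence of the data we use two known facts. The Dirichlet ground state energy per unit volume has a thermodynamic limit $e_0(\varrho)$, locally uniformly in $\varrho$ \cite{Ruelle}. Moreover, $e_0(\varrho)=\frac g2\varrho^2+\fe(\varrho)+o(\varrho^{5/2})$ \cite{YY,FS}.

Fix $\varrho$. Divide the original torus into cubes of side about $L^{1/2}$, separated by corridors of width $R_0$. Distribute the $N$ particles among the cubes in proportion to the mass of $\rho(0)$, up to rounding. In the cube centered at $Ly$, take the real Dirichlet ground state multiplied by $\exp(i\varrho^{1/2}u(0,y)\cdot\sum x_j)$. Let $\Psi$ be the normalized symmetrized product of these functions. As $N\to\infty$, we have $d(0)\to0$ and
\[
\Ec(0)\to\int_{\T^3}\Big(\varrho^{-2}e_0(\varrho\rho)-\frac g2\rho^2-\varrho^{1/2}\fe(\rho)\Big)\Big|_{\tau=0}=o(\varrho^{1/2}).\qedhere
\]
\end{proof}

\section{Proof of the counting estimates}\label{sec:count}

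It remains to prove Lemma \ref{count}. Choose $r_0\le R_0$ such that $v\ge v(0)/2$ on $|x|\le r_0$. Divide space into \emph{small cubes} of diameter $r_0/n$, and let $m_Q$ be the number of particles in the small cube $Q$. These particles have potential energy at least $c_*n^2m_Q(m_Q-1)$.

\begin{proof}[Proof of {\rm(a)}]
We use the Lieb--Yngvason bound \cite[Theorem 2.4]{LSSY}. It says that the Neumann energy of $m'$ bosons in a cube of side $l$, with scattering length $a$, is at least $4\pi am'^2l^{-3}(1-CY^{1/17})$. Here $Y=4\pi m'a^3/(3l^3)$ must be smaller than a fixed constant, and $l/a>C'Y^{-6/17}$.

In our case $l=6$ and $a=\fa/n$. So for large $n$ the bound covers $\delta n\le m'\le c_*n^3$. For $m'\ge C_*n^3$, Cauchy--Schwarz gives $\sum m_Q(m_Q-1)\ge c_*m'^2/n^3$. The range in between follows because the energy increases with $m'$.
\end{proof}

\begin{proof}[Proof of {\rm(b)}]
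All integrals are over close pairs $x,y$ with $y\in B_2$. Let $m_y$ be the number of particles within distance $2R_0/n$ of $y$. It acts on $Y_{xy}$, so it does not count $x$ and $y$. Such a ball meets at most $C_1$ small cubes. We distinguish $m_y\le2C_1$ and $m_y>2C_1$.

In the first case we use $n^2\int|\psi|^2\lesssim\int(|\nabla\psi|^2+V|\psi|^2)$ on the ball $|r|\le R_0/n$, in the variable $x$. The potential term is bounded by $\V$. For the gradient, note that
\[
\nabla_xY_{xy}=a_yZ_x-a^*(\nabla_x\omega_x)a_y\Phi-\nabla(f+\omega)(r)\Phi .
\]
Because $m_y\le2C_1$, the first term contributes $O(D^{\rm cl})$. The second contributes $O(\|\nabla\omega\|_2^2\,n^{-3}(\delta n)^4)=O(\delta^4)$, and the third contributes $o(1)$.

In the second case we may interchange $Y_{xy}$ and $a_xa_y\Psi$, since
\begin{equation}\label{swap}
n^2\iint\|1_{\{m_y\ge1\}}\Phi\|^2\lesssim n^2n^{-6}(\delta n)^3=o(1).
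\end{equation}
So we have to count the close pairs with $m_y>2C_1$. Assign to each such pair the most populated small cube $Q$ which meets the ball around $y$. Then $m_Q\ge3$. Both members of the pair lie in cubes near $Q$ which have at most $m_Q$ particles, so $O(m_Q^2)$ pairs are assigned to $Q$. Hence $n^2$ times the count is bounded by a constant times the potential energy of the pairs in $B_3$ with $m_y\ge1$. Since \eqref{swap} also holds on $B_3$, this is $O(\V)+o(1)$.

The same argument with $\Phi$ replaced by $0$ proves the last statement of the lemma.
\end{proof}

\end{document}
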